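\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\pf{\noindent\textbf{Proof.} }
\newcommand\ta{\tilde a}
\newcommand\tb{\tilde b}
\newcommand\td{\tilde\delta}
\newcommand\om{\omega}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title[Modules over biserial algebras]{The normal shapes of the modules over biserial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Biserial algebras over an algebraically closed field are tame by a theorem of Crawley-Boevey, whose proof produces no list of indecomposable modules. Such a list, made of strings and bands, is known for the special biserial algebras. We obtain the list for an arbitrary biserial algebra.
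\end{abstract}

\maketitle
\tableofcontents

\section*{Preface}

A finite-dimensional algebra is \emph{biserial} if the radical of each indecomposable projective module, left or right, is a sum of two uniserial submodules whose intersection is simple or zero \cite{F}. For the subclass of \emph{special} biserial algebras the indecomposable modules were found by Wald and Waschb\"usch \cite{WW} and by Butler and Ringel \cite{BR}, following Gelfand and Ponomarev \cite{GP} and Ringel \cite{R1}. This subclass contains all representation-finite biserial algebras \cite{SW}. Some local algebras outside it were examined in \cite{R2}.

For the whole class, Vila-Freyer and Crawley-Boevey found a presentation by generators and relations \cite{VC}, and Crawley-Boevey proved tameness by degenerating to special biserial algebras \cite{CB}. That argument does not tell what the modules are. As far as we know, their classification has remained open.

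We give the classification in Theorem~\ref{6.2}. In a biserial algebra some of the zero relations $ax=0$ of a special biserial algebra are replaced by $ax=\om\delta x$, where $\om$ is a scalar and $\delta$ a path. It turns out that one has to discard the strings and bands containing a subword $c\,\delta(a^{-1}\delta)^kx$, where $c,x$ are arrows and $k\ge0$. Each remaining string or band module is corrected by an explicit formula, and in this way every indecomposable module is obtained exactly once.

The method resembles the \emph{grinding} by which Skryabin classified symplectic forms over divided power algebras \cite[\S6]{Sk}. Flags are transferred into one another's factors until nothing more can be refined, and the surviving factors are arranged in linear and cyclic chains. For special biserial algebras this amounts to the older method of functorial filtrations \cite{GP,R1,BR}, to which the order on words in Section~\ref{s1} and the plan of Section~\ref{s5} are due. The new point is that a flag is transferred along an arrow $a$ by the operator $a$ in one direction and by a different operator, $a-\om\delta$, in the other. The two transfers are compared in Section~\ref{s2}. The discarded words are those on which they disagree.

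\section{Biserial algebras, words, flags of subspaces}\label{s1}

Let $K$ be any field and $Q$ a finite quiver. Paths are composed from right to left. Give every vertex two \emph{sides}, and write $\overline S$ for the side opposite to $S$. Suppose that each arrow $a$ is attached to a side $o(a)$ of its source and to a side $e(a)$ of its target, and that the mappings $o$ and $e$ are injective. A path $ax$ of length $2$ is \emph{bad} if $o(a)=e(x)$. A path without bad subpaths is \emph{good}.

Suppose that some arrows are declared \emph{deformed}. For a deformed arrow $a$ we are given a scalar $\om_a\ne0$ and a good path
$$
\delta_a=b_r\cdots b_1,\qquad r\ge1,\qquad o(b_1)=\overline{o(a)},\qquad e(b_r)=\overline{e(a)}.
$$
Deformed arrows $a,b$ are \emph{twins} if $\delta_a=b$ and $\delta_b=a$. For twins we require $\om_a\om_b\ne1$. Put $d_a=\om_a\delta_a$ if $a$ is deformed and $d_a=0$ otherwise, and let $\ta=a-d_a$. Consider the relations
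\begin{equation}\label{rel}
\ta x=0\quad\text{for all bad paths }ax.
\end{equation}

\begin{proposition}[\cite{VC}]\label{1.1}
If $K$ is algebraically closed, then every basic biserial algebra is isomorphic to $KQ/I$ for some data as above and some admissible ideal $I$ containing the elements \eqref{rel}.
\end{proposition}

Here ``admissible'' means that $I$ contains all sufficiently long paths and consists of combinations of paths of length $\ge2$. Until Section~\ref{s6} a \emph{module} is a finite-dimensional representation $M=\bigoplus M_v$ of $Q$ which satisfies \eqref{rel} and is annihilated by all sufficiently long paths.

A \emph{word} consists of an interval of integers, called \emph{positions}, a vertex at each position, and a letter between any two consecutive positions $i,i+1$. The letter is \emph{direct}, written $a$, or \emph{inverse}, written $a^{-1}$, according as it is an arrow going from $i+1$ to $i$ or from $i$ to $i+1$. It occupies the side $o(a)$ at its source position and $e(a)$ at its target position. Two letters meeting at a position must occupy opposite sides. Words are considered up to shift and inversion. A finite word is a \emph{string}. A two-sided periodic word with both direct and inverse letters is a \emph{band}.

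Reading a word from a position outwards through a side $S$, we get a finite or infinite \emph{ray} from $S$. The empty ray is denoted by $1$. At every step there is at most one direct and at most one inverse continuation. Order the rays from $S$ lexicographically by the rule
$$
\text{direct letter}\ <\ \text{end of the ray}\ <\ \text{inverse letter}.
$$
If $w^\infty$ is a periodic ray and $\xi\ne w^\infty$, then $w\xi$ lies strictly between $\xi$ and $w^\infty$.

Let $M$ be a module. Make a direct letter $x$ act on subspaces by $U\mapsto xU$, and an inverse letter $a^{-1}$ by $U\mapsto\ta^{-1}U$. A finite ray $w$ then defines subspaces $w0\subseteq wM$, where $M$ stands for the space at the appropriate vertex. If $wx$ and $wa^{-1}$ are the continuations of $w$, then \eqref{rel} gives
\begin{equation}\label{grind}
w0=wx0\ \subseteq\ wxM\ \subseteq\ wa^{-1}0\ \subseteq\ wa^{-1}M=wM.
\end{equation}
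When $x$ or $a$ is absent, read $xM=0$ or $a^{-1}0=M$, respectively. This resembles one step of grinding. Put $F^-(w)=wxM$ and $F^+(w)=wa^{-1}0$. For an infinite ray $\xi$ put $F^-(\xi)=\bigcup w0$ and $F^+(\xi)=\bigcap wM$, where $w$ runs over the initial segments of $\xi$. Since $\dim M<\infty$, for all rays we have
\begin{equation}\label{rec}
F^\pm(x\xi)=xF^\pm(\xi),\qquad F^\pm(a^{-1}\eta)=\ta^{-1}F^\pm(\eta).
\end{equation}

\begin{lemma}\label{1.2}
Let $S$ be a side of a vertex $v$. For rays $\xi<\xi'$ from $S$ we have $F^-(\xi)\subseteq F^+(\xi)\subseteq F^-(\xi')$. Every non-zero $m\in M_v$ belongs to $F^+(\xi)\setminus F^-(\xi)$ for some $\xi$.
\end{lemma}

\pf For the inclusions apply \eqref{grind} to the longest common initial segment of $\xi$ and $\xi'$. If $m\in wM\setminus w0$, then $m$ falls into one of the three gaps of \eqref{grind}. So either $\xi=w$ will do, or $w$ can be lengthened keeping this property. Start with $w=1$.\qed

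\medskip
Thus the spaces $F^\pm(\xi)$ form a finite flag in $M_v$, the \emph{flag at} $S$. Let $i$ be a position of a word, with left ray $\lambda$ and right ray $\rho$. Set
\begin{gather*}
N_i=F^+(\lambda)\cap F^+(\rho),\qquad L_i=N_i\cap F^-(\lambda),\qquad R_i=N_i\cap F^-(\rho),\\
D_i=L_i+R_i=N_i\cap\bigl(F^-(\lambda)+F^-(\rho)\bigr),\qquad P_i=N_i/D_i.
\end{gather*}
The \emph{factors} $P_i$ are additive functors of $M$. No word is a shift of its own inverse, since a reflection can fix neither a letter nor a position. Hence the pairs of rays from opposite sides correspond bijectively to the positions of all words, counted modulo the least period in periodic words. Two flags always have a common adapted basis. Therefore
\begin{equation}\label{sum}
M=\bigoplus\sigma_i(P_i)\quad\text{for any choice of linear sections }\sigma_i:P_i\to N_i,
\end{equation}
the sum being taken over all these positions.

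\section{Comparison of the two operators attached to an arrow}\label{s2}

Fix a module $M$ and a deformed arrow $a$. Write $\om=\om_a$, $\delta=\delta_a=b_r\cdots b_1$ and $\td=\tb_r\cdots\tb_1$. The periodic rays
$$
\xi_a=(\delta^{-1}a)^\infty,\qquad \eta_a=(\delta a^{-1})^\infty,\qquad \zeta_a=(a^{-1}\delta)^\infty
$$
issue from $\overline{o(a)}$, $\overline{e(a)}$ and $o(a)$, respectively. Put
$$
X^\pm=F^\pm(\xi_a),\qquad Y^\pm=F^\pm(\eta_a),\qquad Z^\pm=F^\pm(\zeta_a).
$$
By \eqref{rec}, $Y^\pm=\delta Z^\pm$ and $Z^\pm=\ta^{-1}Y^\pm$.

\begin{lemma}\label{2.1}
If $B\supseteq Y^+$ is a member of the flag at $\overline{e(a)}$, then the preimages of $B$ under $a$ and under $\ta$ coincide.
\end{lemma}

\pf If $\ta m\in F^+(\eta)$, then $am-\ta m=\om\delta m\in F^+(\delta a^{-1}\eta)$. So $\ta m\in Y^+$ implies $am\in Y^+$. If $\ta m\in F^+(\eta)\setminus F^-(\eta)$ with $\eta>\eta_a$, then $\delta a^{-1}\eta<\eta$, whence $am\in F^+(\eta)\setminus F^-(\eta)$ as well.\qed

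\begin{lemma}\label{2.2}
On $M$ we have $\delta=\td+aE$, where the operator $E$ preserves the flag at $\overline{o(a)}$. If $a$ has a twin $b$, then $E=\om_b$. Otherwise $E$ is nilpotent. In particular, $1-\om E$ is invertible, and
\begin{equation}\label{dual}
\ta=a(1-\om E)-\om\td .
\end{equation}
\end{lemma}

\pf We have $\delta-\td=\sum_ib_r\cdots b_{i+1}\,d_{b_i}\,\tb_{i-1}\cdots\tb_1$. The last arrow of $\delta_{b_i}$ forms a bad path with $b_{i+1}$. Applying \eqref{rel} repeatedly we get
$$
b_r\cdots b_{i+1}\,d_{b_i}=d_{b_r}\cdots d_{b_i}.
$$
If this product is non-zero, it is a multiple of a good path $a\pi_i$. So $E$ can be taken to be a combination of the operators $E_i=\pi_i\tb_{i-1}\cdots\tb_1$. There are four cases.

Let $i=1$ and $\pi_1$ be trivial. Then $r=1$, the arrows $a,b_1$ are twins, and $E=\om_{b_1}$.

Let $i=1$ and $\pi_1$ be non-trivial. Then $\pi_1$ is a cycle whose first arrow is $a$, and $\pi_1^\infty$ is the least ray from $\overline{o(a)}$. Hence $\pi_1F^\pm(\xi)=F^\pm(\pi_1\xi)\subseteq F^\pm(\xi)$.

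Let $i>1$ and $\pi_i$ be non-trivial. Then $E_i$ annihilates $F^+(1)=\ker\tb_1$ and has its image in $F^-(1)$, so it preserves the flag.

Let $i>1$ and $\pi_i$ be trivial. Then $i=r$, $\delta_{b_r}=a$ and $b_r=b_1$. For the cycle $\pi=b_{r-1}\cdots b_1$ the ray $(\pi^{-1})^\infty$ is the greatest one. Hence $F^\pm(\xi)\subseteq F^\pm(\pi^{-1}\xi)=E_r^{-1}F^\pm(\xi)$.

Outside the first case $E$ is a combination of non-trivial paths, and so is nilpotent.\qed

\begin{lemma}\label{2.3}
If $\xi<\xi_a$, then $\td F^+(\xi)\subseteq aF^-(\xi)$. For every member $C\subseteq X^-$ of the flag at $\overline{o(a)}$ we have $\ta C=aC$. Also, $\ta X^+\subseteq aX^+$.
\end{lemma}

\pf If $\xi$ does not begin with $\delta^{-1}$, then $\td F^+(\xi)=0$. Otherwise $\xi<\xi_a$ forces $\xi=\delta^{-1}a\xi'$ with $\xi'<\xi$, and $\td F^+(\xi)\subseteq aF^+(\xi')\subseteq aF^-(\xi)$. The second claim now follows from \eqref{dual} by induction along the flag, because $(1-\om E)C=C$. The third follows from \eqref{dual} and $\td X^+\subseteq aX^+$.\qed

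\begin{lemma}\label{2.4}
We have $aZ^-=Y^-$ and $Z^-\subseteq X^+$.
\end{lemma}

\pf The space $Z^-$ is the union of the chain $Z_0=0$, $Z_n=\ta^{-1}\delta Z_{n-1}$. On $Z_n$ the operators $a$ and $\om\delta$ agree modulo $\delta Z_{n-1}$. By induction $aZ_n=\delta Z_n$, whence $aZ^-=Y^-$.

Let $C$ be the smallest member of the flag at $\overline{o(a)}$ containing $Z^-$. By \eqref{dual},
$$
\td Z^-\subseteq aC+\ta Z^-\subseteq aC+Y^-=aC.
$$
So the member $\td^{-1}aC$ contains $Z^-$, and therefore contains $C$. Iterating we get $C\subseteq X^+$.\qed

\medskip
Let $i$ be a position of a word, lying at the source vertex of an arrow $a$. We call the pair $(a,i)$ \emph{marked} if $a$ is deformed and the ray from $i$ through $o(a)$ is less than $\zeta_a$.

Now consider a letter $a^{\pm1}$ with source position $s$ and target position $t$. The rays from $s$ are $\xi$ and $a^{-1}\eta$, and the rays from $t$ are $a\xi$ and $\eta$, for some $\xi,\eta$. The \emph{operator} of the letter is $u=\ta$ if $(a,s)$ is marked, that is, if $\eta<\eta_a$. Otherwise it is $u=a$. For a deformed $a$ the letter will be called
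$$
\begin{array}{ll}
\text{\emph{null}}&\text{if }\eta<\eta_a,\ \xi>\xi_a;\\
\text{a \emph{tail letter of the 1st type}}&\text{if }\eta<\eta_a,\ \xi=\xi_a;\\
\text{a \emph{tail letter of the 2nd type}}&\text{if }\eta=\eta_a,\ \xi>\xi_a.
\end{array}
$$
All other letters are \emph{regular}.

\begin{proposition}\label{2.5}
At a null letter $P_s=P_t=0$. At any other letter $uN_s\subseteq N_t$ and
\begin{equation}\label{ext}
u\bigl(N_s\cap F^-(a^{-1}\eta)\bigr)\subseteq N_t\cap F^-(\eta),\qquad
u\bigl(N_s\cap F^-(\xi)\bigr)=N_t\cap F^-(a\xi).
\end{equation}
The induced mapping $\bar u:P_s\to P_t$ has the following properties.

{\rm1)} At a regular letter $\bar u$ is bijective and $uN_s=N_t$. If $\eta=\eta_a$ and $\xi=\xi_a$, then $\ta$ induces a bijection too.

{\rm2)} At a tail letter of the 1st type $\bar u$ is injective.

{\rm3)} At a tail letter of the 2nd type $uN_s=N_t$ and $uD_s=D_t$.
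\end{proposition}

\pf Write $B^\pm=F^\pm(\eta)$ and $C^\pm=F^\pm(\xi)$, so that $N_s=\ta^{-1}B^+\cap C^+$ and $N_t=B^+\cap aC^+$. At a null letter Lemma~\ref{2.4} gives $\ta^{-1}B^+\subseteq Z^-\subseteq C^-$ and $B^+\subseteq Y^-\subseteq aC^-$. So both factors vanish.

(i) Let $\eta\ge\eta_a$. By Lemma~\ref{2.1}, $a$ maps $\ta^{-1}B^+\cap C^\pm$ onto $B^+\cap aC^\pm$. It maps $\ta^{-1}B^-$ into $B^-$, by Lemma~\ref{2.1} if $\eta>\eta_a$ and by Lemma~\ref{2.4} if $\eta=\eta_a$. Thus $a$ satisfies \eqref{ext} and induces a surjection. If $\eta>\eta_a$, then $am\in B^-+aC^-$ implies $m\in\ta^{-1}B^-+C^-$, and the surjection is bijective.

(ii) Let $\xi\le\xi_a$. By Lemma~\ref{2.3}, $\ta C^-=aC^-$ and $\ta C^+\subseteq aC^+$. Hence $\ta$ maps $N_s$ into $N_t$ and satisfies \eqref{ext}. It induces an injection, since $\ta m\in B^-+\ta C^-$ implies $m\in\ta^{-1}B^-+C^-$. If $\xi<\xi_a$, then $\ta C^+=aC^+$ and $\ta N_s=N_t$.

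If both (i) and (ii) apply, we have a surjection and an injection between the same finite-dimensional spaces, and both are bijective. For an arrow which is not deformed both arguments apply without any restriction. Finally, at a tail letter of the 2nd type $B^-=Y^-\subseteq aC^-$, so that $D_t=N_t\cap aC^-=aD_s$.\qed

\section{Preparation to the classification: the words with non-zero factors}\label{s3}

\begin{lemma}\label{3.1}
Let $\delta_a$ occur in a word. Denote by $\zeta$ the ray leaving its source through $o(a)$, and by $\zeta'$ the ray leaving its target through $e(a)$. Suppose that either $\zeta'>a\xi_a$, or $\zeta'=a\xi_a$ and $\zeta\le\zeta_a$. Then every letter $b_j$ of this occurrence is regular and has the operator $b_j$.
\end{lemma}

\pf We may assume that $b=b_j$ is deformed. If $j<r$, the ray $\eta$ of this letter begins with an inverse letter, so $\eta>\eta_b$. If $j=r$, then $\eta=\zeta'$. Both $\eta_b=(\delta_bb^{-1})^\infty$ and $a\xi_a=ab_1^{-1}\cdots b_r^{-1}a\cdots$ begin with $a$. Comparing the next two letters we see that $\eta_b\le a\xi_a$, with equality only for twins. So $\eta>\eta_b$, except when $a,b$ are twins and $\zeta'=a\xi_a$. In that case $\eta=\eta_b$ and $\xi=\zeta\le\zeta_a=\xi_b$.\qed

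\medskip
A word with a tail letter of the 1st or the 2nd type is, respectively, of the form
$$
(\cdots\delta_aa^{-1}\delta_aa^{-1}\delta_a)\,\zeta\quad\text{with }\zeta\le1,\qquad
(\zeta')^{-1}(\delta_aa^{-1}\delta_aa^{-1}\cdots)\quad\text{with }\zeta'\ge1.
$$
The infinite periodic part will be called a \emph{tail} of that type. Its letters $a^{-1}$ are tail letters, and its other letters are regular by Lemma~\ref{3.1}. Hence a word has at most one tail at each end, and neither tail contains a tail letter of the other. Removing each innermost tail letter and everything beyond it, we are left with the \emph{core}. It contains the innermost copy of $\delta_a$ of each tail. By Proposition~\ref{2.5}, $\dim P_i$ does not increase as $i$ moves outwards along a tail.

A \emph{zigzag} is a subword $\delta_a(a^{-1}\delta_a)^k$, $k\ge0$, of a word or of its inverse, which is adjacent to a letter $a^{-1}$ at neither end. Its left end is its \emph{target} and its right end is its \emph{source}. It is \emph{inner} if neither of these is an end of the word. An inner zigzag with its two neighbouring letters reads
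\begin{equation}\label{forb}
c\,\delta_a(a^{-1}\delta_a)^k\,x,
\end{equation}
where $c,x$ are arrows. A string or band without inner zigzags will be called \emph{permitted}.

If $(a,i)$ is marked and the other ray from $i$ exceeds $\xi_a$, then $i$ lies in a zigzag. In particular, every null letter lies in a zigzag. The letters $a^{-1}$ of a zigzag are null, and its other letters are regular by Lemma~\ref{3.1}. Its neighbouring letters $x$ and $c$ are regular too, because the ray $\eta$ of $x$ begins with an inverse letter and the ray $\xi$ of $c$ begins with a direct one. Thus
\begin{equation}\label{apart}
\text{a zigzag neither contains a tail letter nor is adjacent to one.}
\end{equation}

Call a word $\gamma$ \emph{proper} if it has no zigzags, and either it is a band or each of its infinite ends is a tail. A \emph{system} $V$ on $\gamma$ consists of finite-dimensional spaces $V_i$ and linear mappings $V_s\to V_t$, one for each letter. The mappings must be bijective at regular letters, injective at tail letters of the 1st type, and surjective at those of the 2nd type. If $\gamma$ is not a band, almost all $V_i$ must vanish. If $\gamma$ is a band, the data must repeat with the least period of $\gamma$. In this case a system amounts to a finite-dimensional $K[T,T^{-1}]$-module.

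Denote by $\beta_a$ the band $\cdots\delta_aa^{-1}\delta_aa^{-1}\cdots$. For a system on $\beta_a$ let $T_a$ be the mapping along $\delta_a$ followed by the inverse of the mapping along $a$. The system is \emph{exceptional} if $T_a$ has the eigenvalue $\om_a^{-1}$. For twins $\beta_a=\beta_b$ and $T_b=T_a^{-1}$, and the condition for either twin makes the system exceptional. In no other case do two of these bands coincide.

\begin{proposition}\label{3.2}
If some factor of $M$ along a word $\gamma$ is non-zero, then $\gamma$ is proper, and the spaces $P_i$ with the mappings $\bar u$ form a non-exceptional system $P^\gamma(M)$.
\end{proposition}

\pf Suppose that $\gamma$ has a zigzag. By \eqref{apart} it lies, with its neighbouring letters, in the core or within a copy of some $\delta_c$ in a tail. In the second case it also occurs in the core. The factor at the source of a zigzag vanishes because $Z^-\subseteq X^+$. All letters of the core are regular or null. So all factors vanish on the core, and hence on the tails, a contradiction.

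If $\gamma$ is periodic, it is a band, since $F^+(\xi)=0$ for an infinite ray of direct letters. If it is not periodic, then almost all $P_i$ vanish by \eqref{sum}. Moving towards an infinite end we then meet a letter at which the dimension drops. This letter belongs to a tail at that end.

Finally, let $\gamma=\beta_a$. By Lemma~\ref{3.1} the mapping along $\delta_a$ is induced by $\delta_a$. Since $\ta$ induces a bijection, $1-\om_aT_a$ is invertible.\qed

\medskip
Let $w$ be a permitted string. An end of $w$ is an end of at most one zigzag, as the last letter determines the arrow $a$. Denote by $\widehat w$ the word obtained by continuing each zigzag periodically to infinity beyond the end of $w$ which it reaches. If $w$ is itself a zigzag, we continue it at the source only. In this case we also denote by $\check w$ the word obtained by continuing it at the target only. Let $K_w$ consist of the spaces $K$ and the identity mappings on $w$, with zero spaces outside $w$.

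\begin{lemma}\label{3.3}
The indecomposable systems on the proper words other than bands are $K_w$ on $\widehat w$, for all permitted strings $w$, and $K_w$ on $\check w$, for those which are zigzags. There are no repetitions in this list.
\end{lemma}

\pf A representation of a linear quiver is a sum of interval representations. The conditions on the mappings say that each interval $w$ is obtained by cutting every tail at a tail letter. Each cut end is an end of a zigzag of $w$. Each zigzag of $w$ has a cut end, since otherwise it would be a zigzag of the proper word. It cannot have two, by the description of the inner end of a tail. So $w$ is permitted and the word is $\widehat w$ or $\check w$.

Conversely, the infinite ends of $\widehat w$ and $\check w$ are tails. By \eqref{apart} a zigzag of one of these words would yield a zigzag of $w$ which has not been continued. There is no such zigzag.\qed

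\section{The standard modules}\label{s4}

Let $V$ be a system on a proper word $\gamma$. Consider the space $\bigoplus V_i$, where $i$ runs over all positions, or over one period of a band. For an arrow $a$ let $a_0$ act on $V_i$ by the mapping at the letter $a^{\pm1}$ with source $i$, and by zero if there is no such letter. For a path $\pi$ let $\pi_0$ be the corresponding product. It is zero if $\pi$ is bad. These operators define the usual string or band representation $M_0(\gamma,V)$. We define $M(\gamma,V)$ on the same space by setting, for $v\in V_i$,
\begin{equation}\label{std}
av=\begin{cases}
a_0v+\om_a(\delta_a)_0\,v&\text{if $(a,i)$ is marked},\\
a_0v&\text{otherwise}.
\end{cases}
\end{equation}
Put $\kappa=1-\om_a\om_b$ if $a$ has a twin $b$ and $(b,i)$ is marked, and $\kappa=1$ otherwise. Thus $\kappa\ne0$.

\begin{lemma}\label{4.1}
$M(\gamma,V)$ is a module. Every good path $\pi$ of length $\ge2$ acts on it as $\pi_0$. If $a$ is deformed, $v\in V_i$, and $\zeta$ is the ray from $i$ through $o(a)$, then
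\begin{equation}\label{tilde}
\ta v=\kappa a_0v\quad\text{for }\zeta<\zeta_a,\qquad
\ta v=\kappa a_0v-\om_a(\delta_a)_0v\quad\text{for }\zeta=\zeta_a.
\end{equation}
\end{lemma}

\pf Call a position a \emph{sink} if both its rays begin with direct letters. All arrows act as zero at a sink. Suppose that the second term in \eqref{std} is non-zero. The ray $\xi$ from $i$ through $\overline{o(a)}$ then begins with $\delta_a^{-1}$, and $\xi\le\xi_a$ since $\gamma$ has no zigzags. Hence
\begin{equation}\label{low}
\xi=\delta_a^{-1}a\xi',\qquad\text{where }\xi'<\xi\ \text{ or }\ \xi'=\xi=\xi_a.
\end{equation}
So the second term lies at a sink. In particular, long paths act as zero.

If $gf$ is a good path of length $2$, then $gf=gf_0$. When $g$ is deformed, the first arrow of $\delta_g$ forms a bad path with $f$. Hence $gf_0=g_0f_0$ in all cases, and the claim on $\pi$ follows by induction.

This proves \eqref{tilde} when $\delta_a$ has length $\ge2$. Let $\delta_a=b$. Then $bv-b_0v$ is $\om_b(\delta_b)_0v$ if $(b,i)$ is marked and zero otherwise. The first arrow of $\delta_b$ is $a$, and for $\zeta\le\zeta_a$ the vector $a_0v$ is zero or lies at a sink. So $(\delta_b)_0v=0$ unless $\delta_b=a$, and \eqref{tilde} follows.

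Finally, let $ax$ be bad. By \eqref{low} the image of $x$ is supported at positions whose ray through $o(a)=e(x)$ begins with $x$. There $a_0$ vanishes, and so does $\ta$ by \eqref{tilde}.\qed

\begin{proposition}\label{4.2}
Let $V$ be non-exceptional. The factors of $M(\gamma,V)$ vanish along all words other than $\gamma$. The system $P^\gamma(M(\gamma,V))$ is obtained from $V$ by multiplying the mapping at each letter with marked $(a,s)$ by $\kappa$.
\end{proposition}

\pf For a ray $\xi$ let $G(\xi)$ be the sum of the spaces $V_i$ over the positions having $\xi$ as one of their rays. Put $G^+(\xi)=\sum_{\xi'\le\xi}G(\xi')$ and $G^-(\xi)=\sum_{\xi'<\xi}G(\xi')$. We will verify two assertions.

(I) The operator $a$ maps $G^+(\xi)$ into $G^+(a\xi)$ and induces a surjection $G(\xi)\to G(a\xi)$.

(II) The operator $\ta$ annihilates $G^+(1)$ at $o(a)$, maps $G^+(a^{-1}\eta)$ into $G^+(\eta)$, and induces an injection $G(a^{-1}\eta)\to G(\eta)$.

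Both are clear if $a$ is not deformed, so let it be deformed, with $\delta=\delta_a$.

The inclusion in (I) follows from \eqref{low}. For $\xi\ne\xi_a$ the induced mapping is $a_0$, which is surjective. The positions with the ray $\xi_a$ fall into series, one for each periodic stretch of $\gamma$, and each series can be treated separately. In a series either no pair $(a,i)$ is marked or all are. In the first case the mapping is again $a_0$, and the letters are regular. In the second case the stretch is a tail of the 1st type. There $\delta_0$ is bijective and $a_0\delta_0^{-1}$ is nilpotent, so $a_0+\om_a\delta_0$ is bijective.

In (II) the rays less than $\zeta_a$ are covered by \eqref{tilde}. If $v\in G(a^{-1}\eta)$ with $\eta>\eta_a$, then $\ta v-a_0v=-\om_a\delta v$ lies in $G^+(\delta a^{-1}\eta)\subseteq G^-(\eta)$ by (I). So for $\eta\ne\eta_a$ the induced mapping is $a_0$ up to non-zero scalars, and is injective. For $\eta=\eta_a$ it is $\kappa a_0-\om_a\delta_0$. If $\gamma=\beta_a$, then $\kappa=1$, and the mapping is injective because $V$ is non-exceptional. Otherwise consider a series of positions with the ray $\zeta_a$. The operators $a_0$ and $\delta_0$ move along it in opposite directions. If the other rays are less than $\xi_a$, then $a_0$ is injective. If they are greater, then $\delta_0$ is injective by Lemma~\ref{3.1}. In both cases injectivity follows by looking at an extreme non-zero component of a vector.

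By (I), (II) and induction on the length of $w$, the space $w0$ is the sum of the $G(\xi)$ with $\xi$ less than all rays beginning with $w$. Likewise $wM$ is obtained from $w0$ by adding the $G(\xi)$ with $\xi$ beginning with $w$. Hence $F^\pm=G^\pm$, which identifies the factors. The mappings between them are given by \eqref{std} and \eqref{tilde}.\qed

\section{Recovering a module from its factors}\label{s5}

Fix a module $M$ and a proper word $\gamma$. A family $m_i\in N_i$, given on an interval of positions, is a \emph{solution} if $um_s=m_t$ at each letter of the interval. By \eqref{ext} every element of $R_i$ extends to the right to a solution with values in the spaces $R_j$. Similarly, every element of $L_i$ extends to the left within the spaces $L_j$.

\begin{lemma}\label{5.1}
If $\gamma$ is a band different from all $\beta_a$, these extensions can be chosen to vanish from some place on.
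\end{lemma}

\pf By symmetry it suffices to move to the right. Let $\rho$ be the right ray from the current position. We keep track of a ray $\rho'<\rho$ such that the current vector $m$ lies in $F^+(\rho')$. No ray of $\gamma$ equals any $\xi_a$ or $\eta_a$.

If $\rho=a\xi$, then $\rho'=a\xi'$ with $\xi'<\xi$, and $m=um'$ for some $m'\in F^+(\xi')$. When $u\ne a$, this holds by Lemma~\ref{2.3}. The vector $m'$ lies in $N_s$, by Lemma~\ref{2.1} when $u\ne\ta$.

If $\rho=a^{-1}\eta$, the next vector is $um$. For $u=\ta$ it is zero if $\rho'\le1$, and lies in $F^+(\eta')$ if $\rho'=a^{-1}\eta'$. Let $u\ne\ta$, so that $\eta>\eta_a$. If $\rho'=a^{-1}\eta'\ge\zeta_a$, then $am\in F^+(\eta')$ by Lemma~\ref{2.1}. If $\rho'<\zeta_a$, then $am=\ta m+\om_a\delta_am\in F^+(\delta_a\rho')$, and we replace $\rho'$ by $\delta_a\rho'<\eta_a$. Call this last step a \emph{jump}.

Every other step produces zero or shortens the common initial segment of $\rho$ and $\rho'$. So we may suppose that a jump occurs. Since $\eta>\eta_a$, we have
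$$
\eta=(\delta_aa^{-1})^k\,b_r\cdots b_{j+1}\,f^{-1}\cdots\quad\text{for some }k\ge0,\ 1\le j\le r.
$$
On reaching the letter $f^{-1}$ the ray $\rho'$ has become $b_j\cdots b_1\rho'$. The next step produces zero or is another jump. Thus, as long as zero is not produced, the initial run of direct letters in $\rho'$ keeps growing. But $F^+(\rho')=0$ once this run is long enough.\qed

\begin{proposition}\label{5.2}
There exist sections $\sigma_i:P_i\to N_i$ such that $u\sigma_s=\sigma_t\bar u$ at every letter of $\gamma$. For a band they can be chosen to repeat with its least period.
\end{proposition}

\pf 1) Let $\gamma$ not be a band. By Lemma~\ref{3.3} it suffices to lift one summand $K_w$ of $P^\gamma(M)$. We need a solution on $w$ which represents its basis vectors. In addition we need $am_i=0$ at an end $i$ of $w$ where a tail of the 2nd type has been cut.

Start at the right end of $w$ and move to the left. By Proposition~\ref{2.5} we can satisfy the end condition, pass the tail letters in the inward direction, and pass the regular letters in either direction. This gives a solution $m'$ covering the core. Starting at the left end we get another one, $m''$. On the core $m'_i-m''_i\in L_i+R_i$. If there is no tail of the 2nd type, write $m'_i-m''_i=l_i+r_i$ at one position and extend $l_i$ to the left and $r_i$ to the right. Then $m''+l$ and $m'-r$ join into the required solution.

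Suppose that the right tail is of the 2nd type, and let $q$ be its inner end. The right ray from $q$ is $\eta_a$ and the left one is $\ge1$. Since $Y^-\subseteq aM$, we have $R_q\subseteq L_q$. So $l_q=m'_q-m''_q$ extends to the left, and $m''+l$ joins with $m'$. This is enough unless the left tail is also of the 2nd type.

In that case let $q'$ be the inner end of the left tail, and $a'$ its arrow. We have $q'<q$. Indeed, $q'=q$ is impossible as the left ray from $q$ is $\ge1$. If $q<q'$, the letters between them would lie in the innermost copies of both $\delta_a$ and $\delta_{a'}^{-1}$, and so be both direct and inverse. Now the letter to the right of $q'$ is $c^{-1}$ with $ca'$ bad. The space $F^-(\eta_{a'})$ lies in $a'M$ by Lemma~\ref{2.4}, so it is annihilated by $\tilde c$. Since $\eta_{a'}$ begins with a direct letter, it is also annihilated by $c$, by Lemma~\ref{2.3}. This space contains $l_{q'}$. Hence we may replace $l_i$ by zero for all $i\le q'$, which restores the condition at the left end.

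2) Let $\gamma$ be a band of least period $n$, different from all $\beta_a$. Choose $\sigma_0$ and extend it through the regular letters to $\sigma_1,\ldots,\sigma_n$. Write $\sigma_n-\sigma_0=\varepsilon+\varepsilon'$, with values in $R_0$ and $L_0$, respectively. By Lemma~\ref{5.1} there are mappings $\tau_i:P_i\to R_i$ for $i\ge0$, almost all zero, with $\tau_0=\varepsilon$ and $u\tau_s=\tau_t\bar u$. Adding $\sum_{k\ge0}\tau_{i+kn}$ to $\sigma_i$ removes $\varepsilon$. The term $\varepsilon'$ is removed by moving to the left.

3) Let $\gamma=\beta_a$, and use the notation of Section~\ref{s2} for its letter $a^{-1}$. Put $V=P_s$, $T=T_a$ and $\Theta\tau=\delta\tau-a\tau T$. It suffices to find a section $\sigma:V\to N_s$ with $\Theta\sigma=0$, since the other sections are then obtained by applying $b_1,\ldots,b_r$. For any section, $\Theta\sigma$ takes values in $D_t$. By Lemma~\ref{2.4},
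$$
D_s=Z^-+(Z^+\cap X^-),\qquad D_t=Y^-+(Y^+\cap aX^-).
$$
We must show that every mapping $V\to D_t$ is $\Theta\tau$ for some $\tau:V\to D_s$. We have
$$
\Theta\tau=\delta\tau(1-\om T)-\ta\tau T=a(E\tau-\tau T)+\td\tau .
$$
The first expression, with induction along the chain $Z_n$ of Lemma~\ref{2.4}, shows that $\Theta$ maps $\operatorname{Hom}(V,Z^-)$ onto $\operatorname{Hom}(V,Y^-)$. By Lemma~\ref{2.2} and Proposition~\ref{3.2}, $E$ and $T$ have no common eigenvalue. So $\tau\mapsto E\tau-\tau T$ is bijective on $\operatorname{Hom}(V,C)$ for each member $C$ of the flag at $\overline{o(a)}$. The second expression, with Lemma~\ref{2.3} and induction along this flag, shows that $\Theta$ maps $\operatorname{Hom}(V,X^-)$ onto $\operatorname{Hom}(V,aX^-)$. Finally, if $\Theta\tau$ takes values in $Y^+=\delta Z^+$, then $U=\tau V+Z^+$ satisfies $\ta U\subseteq\delta U$. Hence $U\subseteq Z^+$, and $\tau$ takes values in $Z^+$.\qed

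\begin{proposition}\label{5.3}
Every module is a direct sum of modules $M(\gamma,V)$ with $\gamma$ proper and $V$ non-exceptional.
\end{proposition}

\pf For each $\gamma$ with non-zero factors let $V$ be obtained from $P^\gamma(M)$ by dividing the mapping at each letter with marked $(a,s)$ by $\kappa$. There are no such letters in $\beta_a$, so $V$ is non-exceptional. The sections of Proposition~\ref{5.2} give a linear mapping $\sigma:M(\gamma,V)\to M$. In view of \eqref{sum} it remains to check that $\sigma$ is a homomorphism.

Let $v\in V_i$. If $(a,i)$ is not marked, then $a\sigma v=\sigma av$ by construction. If it is marked, then $\ta\sigma v=\sigma\ta v$ by \eqref{tilde}. In both cases we use that $\ta N_i=0$ when no letter $a^{\pm1}$ has its source at $i$.

Proceed by induction on the length of the longest path of $\gamma$ starting at $i$. The arrows send $v$ to positions where this length is smaller. These positions span a submodule on which $\sigma$ is a homomorphism. Put $\varepsilon_a=a\sigma v-\sigma av$. For a marked $(a,i)$ we obtain
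$$
\varepsilon_a=\om_a(\delta_a\sigma v-\sigma\delta_av)=\om_a\,b_r\cdots b_2\,\varepsilon_b,\qquad\text{where }b=b_1.
$$
If $(b,i)$ is not marked, this is zero. Otherwise the same formula for $b$ gives $\varepsilon_a=\om_a\om_b\,\pi\varepsilon_a$ for some path $\pi$. Either $\pi$ is non-trivial and acts nilpotently, or $a,b$ are twins and $\om_a\om_b\ne1$. In both cases $\varepsilon_a=0$.\qed

\section{Normal shape of the indecomposable modules}\label{s6}

Recall that a string or band is permitted if neither it nor its inverse has a subword \eqref{forb}. For a permitted string $w$ put $M(w)=M(\widehat w,K_w)$, and let $M_0(w)$ be the usual string representation. Thus $M(w)$ has a basis indexed by the positions of $w$, and the arrows act by \eqref{std}.

\begin{theorem}[$K$ is arbitrary]\label{6.1}
The following is a complete list, without repetitions, of the finite-dimensional indecomposable nilpotent representations of $Q$ with the relations \eqref{rel}\/{\rm:}

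{\rm1)} the modules $M(w)$, where $w$ is a permitted string\/{\rm;}

{\rm2)} the modules $M(\gamma,V)$, where $\gamma$ is a permitted band and $V$ is an indecomposable finite-dimensional $K[T,T^{-1}]$-module.

Words are taken up to shift and inversion, and $V$ up to isomorphism.
\end{theorem}

\pf By Propositions~\ref{4.2} and~\ref{5.3}, the systems $P^\gamma(M)$ determine $M$, and every finite collection of non-exceptional systems on proper words occurs. This correspondence respects direct sums. So the indecomposable modules correspond bijectively to the indecomposable non-exceptional systems. By Lemma~\ref{3.3} the resulting list differs from the stated one in a single respect. It contains the modules $M(\check w,K_w)$ for the permitted strings $w=\delta_a(a^{-1}\delta_a)^k$, and it omits the exceptional systems. We show that these give the same modules.

The words $w$ and $\beta_a$ are permitted simultaneously, namely when $\delta_a$ has no inner zigzag. In $\check w$ and in $\beta_a$ every sink is entered by $a$ and $b_r$. So by \eqref{low} the second term of \eqref{std} can occur only for the arrow $a$, or for $b_r$ when $\delta_{b_r}=a$. In the latter case $b_r=b_1$ and the position is the source of a copy of $\delta_a$, so the pair is not marked, by Lemma~\ref{3.1}. At the sources of these copies the pairs $(a,i)$ are all marked in $\check w$ and are not marked in $\beta_a$. Identify the sources and the targets in $M(\check w,K_w)$ by means of $\delta_a$. Then $a$ acts between them by a Jordan block of size $k+1$ with eigenvalue $\om_a$. Thus $M(\check w,K_w)\cong M(\beta_a,V)$, where $T_a$ is a Jordan block of size $k+1$ with eigenvalue $\om_a^{-1}$. As $a$ and $k$ vary, each indecomposable exceptional system occurs once.\qed

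\medskip
Let $A=KQ/I$ be as in Proposition~\ref{1.1}. Denote by $I_0$ the set of elements of $I$ which are combinations of good paths. Let $A_0$ be the quotient of $KQ$ by the ideal generated by $I_0$ and all bad paths. It is a special biserial algebra. Every indecomposable $A_0$-module is a string or band representation of $Q$, as is seen from Theorem~\ref{6.1} with no deformed arrows.

\begin{theorem}\label{6.2}
The indecomposable $A$-modules are those modules $M(w)$ and $M(\gamma,V)$ of Theorem~\ref{6.1} for which $M_0(w)$, respectively $M_0(\gamma,V)$, is an $A_0$-module. Thus formula \eqref{std} gives a bijection, preserving dimension vectors, from the isomorphism classes of indecomposable $A_0$-modules with permitted words onto the isomorphism classes of all indecomposable $A$-modules.

If $K$ is algebraically closed, this describes the indecomposable modules over every biserial $K$-algebra, up to Morita equivalence.
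\end{theorem}

\pf If $\pi$ is a good path and $a\pi$ is not, then $a\pi\equiv d_a\pi$ modulo \eqref{rel}, and $d_a\pi$ is a multiple of a good path. By induction every path is congruent to a multiple of a good path of at least the same length. Hence $I$ is generated by $I_0$ and the elements \eqref{rel}. The paths occurring in $I_0$ have length $\ge2$. By Lemma~\ref{4.1}, $I_0$ acts in the same way on $M(\gamma,V)$ and on $M_0(\gamma,V)$. It remains to apply Theorem~\ref{6.1} and Proposition~\ref{1.1}.\qed

\begin{corollary}[$K$ is algebraically closed]\label{6.3}
Either the indecomposable $A$-modules involve only finitely many bands, or the number of bands of period $\le n$ which give an $A$-module for every $V$ grows exponentially in $n$. In particular, a biserial algebra of polynomial growth is domestic.
\end{corollary}

\pf Let $J$ be the set of paths occurring in elements of $I_0$. It contains all long good paths. A permitted band avoiding $J$ gives an $A$-module for every $V$. Suppose that a band containing $\pi\in J$ gives a non-zero $A$-module. Then $\pi$ must cancel against another path $\pi'$ joining the same positions modulo the period. The period is then $\pi\pi'^{-1}$, and there are finitely many such bands.

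The paths in $J$, the words \eqref{forb} and their inverses form a regular language. So the two-sided words avoiding them are the words read along the two-sided walks in a finite labelled graph, in which the edges leaving a vertex have distinct labels. Each periodic word is read along a closed walk. If every strongly connected component is a point or a cycle, there are finitely many periodic words. Otherwise some vertex lies on two closed walks with different first labels, and their products give exponentially many.\qed

\medskip
\noindent\textbf{Remarks.}
1) Take $A=K\langle x,y\rangle/(x^2-(yx)^n,\,y^2)$. The bad paths are $x^2$ and $y^2$, and the only deformed arrow is $x$, with $\delta=(yx)^{n-1}y$. The indecomposable modules are indexed by the strings and bands for $K\langle x,y\rangle/(x^2,y^2)$, as in \cite{R1}, which avoid the words $x\delta(x^{-1}\delta)^kx$, $k\ge0$, and their inverses.

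2) The classification uses algebraic closedness only through Proposition~\ref{1.1}. Over an arbitrary field Theorem~\ref{6.2} holds for every algebra having a presentation of that kind.

\end{document}
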